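\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,float}
\floatstyle{ruled}
\newfloat{algo}{htbp}{lop}[section]
\floatname{algo}{Algorithm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\fr}{\mathsf{frac}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\tO}{\widetilde O}

\title{Parallel $k$-Median at the Approximation Threshold\\ in Nearly Optimal Work}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an \textsf{RNC} algorithm for metric $k$-median that, for every $k$ and every fixed $\eps>0$, opens at most $k$ facilities and is a $(1+2/e+\eps)$-approximation. On $n$ points it does $\tO(nk)$ work in polylogarithmic depth. The ratio is optimal unless $\mathsf{NP}\subseteq\mathsf{BPP}$, and the work is optimal up to logarithmic factors. This ratio was previously attained only by a sequential algorithm with running time $n^{f(\eps)}$. The same method gives a $(5+\eps)$-approximation for metric $k$-means within the same bounds.

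The main step reduces the problem with an exact budget to rounding with a small \emph{multiplicative} excess in the number of facilities. It replaces the enumeration and local search that earlier algorithms use to remove surplus facilities. We then show that the remaining rounding can be done in a constant number of rounds on a graph of bounded degree.
\end{abstract}

\section{Introduction}

The $k$-median and $k$-means problems ask for $k$ facilities that minimize the total distance, or squared distance, from clients to their nearest facilities. They are standard models of clustering, and most techniques in approximation algorithms have been tried on them. The approximability of metric $k$-median was settled recently. OpenAI~\cite{OAI} gave a $(1+2/e+\eps)$-approximation, which matches the known hardness~\cite{JMS}.

Much less is known in parallel. Blelloch and Tangwongsan~\cite{BT} asked how much of the sequential theory survives when an algorithm must have polylogarithmic depth and do little extra work. They obtained ratios $5+\eps$ for $k$-median and $81+\eps$ for $k$-means, but their depth is polylogarithmic only when $k$ is.

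The main obstacle is the exact budget. The best sequential algorithms first open slightly more than $k$ facilities. They remove the surplus either by the reduction of Li and Svensson~\cite{LS}, which enumerates $n^{f(\eps)}$ instances, or by a procedure that starts from a local optimum~\cite{CGLSS}. Parallel tools have the wrong kind of error for either approach. Parallel LP solvers and simultaneous random openings both exceed the budget by a small \emph{fraction} of $k$, whereas losing even one facility can raise the cost by an unbounded factor.

\subsection{Summary of Results}

We show that the optimal ratio for $k$-median can be attained together with nearly optimal work and polylogarithmic depth. For every $k$, our algorithm opens at most $k$ facilities and with high probability is a $(1+2/e+\eps)$-approximation (Theorem~\ref{thm:main}). Its work is $f(\eps)\,nk\log^{O(1)}n$ and its depth is $f(\eps)\log^{O(1)}n$, where the exponents are absolute constants. For $k$-means the ratio is $5+\eps$.

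Any constant ratio requires $\Omega(nk)$ time in the worst case~\cite{MP04}. Randomization is also necessary, because no deterministic algorithm attains a constant ratio for all $k$ in $\tO(nk)$ time~\cite{CF}. To our knowledge, the ratio $1+2/e+\eps$ was not known in \textsf{RNC} with any polynomial amount of work, nor sequentially in time $f(\eps)n^{O(1)}$.

The proof has three parts.
\begin{itemize}
\item Section~\ref{sec:anchor} computes a set of \emph{anchor} facilities. For some number $K$, there is a near-optimal solution that leaves $\lfloor K/6\rfloor$ units of the budget unused and differs from the anchors in only $O_\eps(K)$ facilities. Here $K$ may be far smaller than $k$.
\item Section~\ref{sec:core} hashes the anchors into $O_\eps(K)$ classes. This produces an instance whose entire budget is $O_\eps(K)$, so the unused units pay for multiplicative errors. If $K$ is bounded by a constant, a constant number of guesses makes the budget exact (Section~\ref{sec:solve}).
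\item Section~\ref{sec:round} rounds a fractional solution, with a small multiplicative excess, in a constant number of parallel rounds.
\end{itemize}

\subsection{Related Work}

Cohen-Addad et al.~\cite{CGLSS} reached ratio $2+\eps$ for $k$-median. Byrka et al.~\cite{BGH} introduced an iterative randomized rounding that gives $2+\eps$ for $k$-median and $5+\eps$ for $k$-means. Ratios below $2$ for $k$-median appear in~\cite{Buhai,BGH2,OAI2}, and the optimal ratio in~\cite{OAI}. Hajiaghayi, Mahdian and Mirrokni~\cite{HMM} use the rounding of~\cite{OAI} to obtain fast sequential algorithms for facility location, where there is no budget.

In parallel, tree embeddings give an $O(\log k)$-approximation for every $k$~\cite{BGT}. Constant ratios are known for Euclidean inputs in the massively parallel model~\cite{CJJLW}.

Our rounding owes its main ingredients to earlier work. The process of opening a facility and reducing its neighbors is from~\cite{BGH}, as is the calculation for $k$-means. The tapered weights, the time-dependent potential, and the comparison inequality in which near facilities pay for far ones are from~\cite{OAI}. Our one-step calculation follows the presentation in~\cite{HMM}. We add the bounded-degree implementation and a short proof of the comparison inequality in the form we need.

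In the reduction, the distinction between instances that are and are not sensitive to the budget comes from~\cite{CGLSS}. Recovery from an accurate anchor solution is studied in~\cite{CGLSS,OAI2}. We also use the radii of Mettu and Plaxton~\cite{MP03}, color coding~\cite{AYZ}, and the guessing of cluster leaders from~\cite{CGKLL}.

\section{Preliminaries and Notation}\label{sec:prelim}

Clients $C$ and facilities $F$ lie in a metric space with distance $d$, and $n=|C|+|F|$. Distinct points may be at distance zero. Client $j$ has a positive integer weight $w_j$, initially $1$. For $X\subseteq F$, $V\subseteq C$ and $i\in F$, let
\[
\cost(X)=\sum_{j\in C}w_j\,d(j,X)^p,\qquad \cost(V,i)=\sum_{j\in V}w_j\,d(j,i)^p,
\]
and let $\opt=\min_{|X|\le k}\cost(X)$. The case $p=1$ is $k$-median and $p=2$ is $k$-means. Put $\alpha_1=1+2/e$ and $\alpha_2=5$.

We assume $\eps$ is small, write $x_+=\max(x,0)$, and often use
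\begin{equation}\label{eq:tri}
(a+b)^p\le(1+\eps)a^p+(2/\eps)\,b^p .
\end{equation}
Constants in $O(\cdot)$ are absolute unless stated otherwise. Those in $O_\eps(\cdot)$ depend only on $\eps$, and $\tO(\cdot)$ also hides a fixed power of $\log n$.

\smallskip\noindent\textbf{Parallel Model.}
We use the \textsf{EREW PRAM} with unit-cost real arithmetic, square roots, random choices and distance queries. Apart from maximal independent sets~\cite{Luby} and the LP solver below, all steps are sorts, prefix sums and elementwise operations on dense matrices.

\smallskip\noindent\textbf{Fractional Solutions.}
For a vector $y\ge0$ on the facilities with total mass $|y|\ge 1$, the cost of assigning every client to its nearest unit of mass is
\[
\fr(y)=\sum_j w_j\int_0^\infty\bigl(1-y(\{i:d(j,i)^p\le r\})\bigr)_+\,dr .
\]

\begin{fact}[Young~\cite{Young}]\label{fact:lp}
Fix $\xi>0$. Given a feasible system $Ax\le a$, $Bx\ge b$, $x\ge0$ with nonnegative coefficients and $N$ nonzeros, one can find $x\ge0$ with $Ax\le(1+\xi)a$ and $Bx\ge b$ in $N\log^{O(1)}N$ work and $\log^{O(1)}N$ depth.
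\end{fact}

We apply this to sums of terms $\int_0^b(1-y(E_r))_+\,dr$, where the sets $E_r$ grow with $r$. Take $1/\xi$ to be an integer. Replace the term by $\xi b\sum_{l=0}^{1/\xi-1}u_l$, with constraints $y(E_{l\xi b})+u_l\ge1$. At the best $u$, this overestimates the term by at most $\xi b$.

\smallskip\noindent\textbf{Preprocessing.}
We first reduce the number of clients by standard sampling~\cite{MP04,Chen}.

\begin{lemma}\label{lem:sample}
In $\tO(nk)$ work and $\tO(1)$ depth, one can replace $C$ by $\tO(k)$ of its members, with integer weights of total $|C|$, so that with high probability $\cost(X)$ is preserved within $1\pm\eps$ for all $|X|\le k$.
\end{lemma}

\begin{proof}
In round $r$, with $n_r$ clients left, sample $O(k\log n)$ of them and remove the $\lceil n_r/2\rceil$ clients nearest to the sample. Let $\nu_r$ be the largest distance of a removed client from the sample.

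Three quarters of the $n_r$ clients are within $(4\,\opt/n_r)^{1/p}$ of an optimal facility. Group these by facility. With high probability the sample hits every group of size at least $n_r/4k$, and such groups contain at least $n_r/2$ clients. Hence $n_r\nu_r^p=O(\opt)$.

Group the removed clients by nearest sample point, and cut the groups into $N+O(k\log n)$ blocks of size at most $\lceil n_r/N\rceil$. Keep one uniformly random client per block, weighted by the block size.

Fix $X$. A singleton block causes no error. Any other block $G$ has $|G|\le2n_r/N$, and its contribution ranges over an interval of length $O(|G|\nu_r)(\nu_r+\min_{j\in G}d(j,X))^{p-1}$. The squared lengths sum to $O(\cost(X)^2/N)$ in each of the $O(\log n)$ rounds. For $N=\Theta(\eps^{-2}k\log^2n)$, Hoeffding's inequality and a union bound over $X$ finish the proof.
\end{proof}

From now on $|C|=\tO(k)$, so we can afford to compute all distances from $C$ to $C\cup F$.

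Run the \textsf{RNC} $2$-approximation for $k$-center of~\cite{BT} on the clients, in $\tO(|C|^2)$ work. Let $R$ be its radius plus $\max_jd(j,F)$. Opening the facility nearest to each center serves every client within $R$, and every solution leaves some client at distance at least $R/5$. If $R=0$ we are done. Otherwise $(R/5)^p\le\opt\le nR^p$, so by trying $\tO(1)$ values we may assume that we know $U$ with
\[
\opt\le U\le(1+\eps)\opt .
\]

\section{Local Rounding}\label{sec:round}

The input in this section is a set $X_0$ of open facilities and $N$ \emph{tokens}. A token is a copy of a facility with mass $1/M$, where $M$ is a constant integer. Together they define a fractional solution, which we assume has total mass at least $1$. We want to open about $N/M$ tokens.

\smallskip\noindent\textbf{Parameters.}
At time $t\ge0$ let $v=e^{-t}$. For $p=2$ put $P=0$ and $\nu=4$. For $p=1$ put
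\[
P=P(v)=\int_0^1re^{-vr}\,dr=\frac{1-(1+v)e^{-v}}{v^2},\qquad \nu=\nu(v)=2(1-e^{-v})-4vP .
\]
The algorithm uses a small constant $\zeta$, $D=\lceil\zeta^{-2}\rceil$, a time horizon $t_0$, and a step size $\sigma$.

\begin{algo}
\begin{enumerate}
\item Open one arbitrary token, and open each token independently with probability $\zeta$. Let $\Gamma(i)$ always denote the tokens strictly closer to token $i$ than every facility opened so far in this step or in $X_0$. Open every token $i$ with $|\Gamma(i)|>D$. Then open every token that lies in more than $D/\zeta$ of the sets $\Gamma(i)$. Let $X_1\supseteq X_0$ be the open set.
\item Set $z_i=1/M$ for all tokens. For $t=0,\sigma,\dots,t_0-\sigma$, do the following \textbf{in parallel} for all $i$.
\begin{enumerate}
\item Raise $R_i$ from $0$, with $q_{hi}=\min\{1,(1-d(i,h)/R_i)_+/P\}$ for $h\in\Gamma(i)$ and $q_{hi}=0$ otherwise. Stop when $\sum_hz_hq_{hi}=1$ or $R_i=d(i,X_1)$. Let $\eta_i=1-\sum_hz_hq_{hi}$.

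\emph{If $P=0$ or $d(i,h)=0$, then $q_{hi}$ jumps from $0$ to $1$ at $R_i=d(i,h)$. At a jump, hold $R_i$ fixed and raise $q_{hi}$ continuously.}
\item Token $i$ \emph{rings} independently with probability $\sigma z_i$. Open it if it rings.
\item Multiply $z_i$ by $(1-\sigma\eta_i)\prod_{h\text{ rings}}(1-q_{hi})$.
\end{enumerate}
\item Open every token that still has $z_i=1/M$.
\end{enumerate}
\caption{Local rounding.}\label{algo:round}
\end{algo}

Algorithm~\ref{algo:round} gives the procedure. Step 2(a) guarantees that $\eta_i>0$ only if $R_i=d(i,X_1)$, and that
\begin{equation}\label{eq:kernel}
q_{hi}>0\ \Rightarrow\ d(i,h)\le R_i(1-Pq_{hi}),\qquad
q_{hi}<1\ \Rightarrow\ d(i,h)\ge R_i(1-Pq_{hi}).
\end{equation}

\subsection{A Comparison Inequality}

This subsection concerns $p=1$. Define
\[
J(q)=1-\frac{1-q}{1-Pq}\ \ge\ (1-P)q+P(1-P)q^2,\qquad
\psi=\max_{0\le q\le1}\bigl(q-J(q)\bigr)=\frac{(1-\sqrt{1-P})^2}{P}.
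\]
As a maximum of convex increasing functions of $P$, $\psi$ is convex and increasing in $P$. It is below $0.077$ at $P=1-2/e$ and below $0.172$ at $P=1/2$. Let $\kappa=0.545$.

\begin{fact}\label{fact:par}
For $0\le v\le1$:
(1) $0.264\le P\le1/2$ and $\nu\ge0$;
(2) $\nu+(2+v)P\le1$;
(3) $(1+v)P\le\kappa$;
(4) $\tau\nu+\psi\le0.2073\,\tau+0.079$ for every $\tau\ge0.45$.
\end{fact}

\begin{proof}
The function $P$ is convex and decreases from $1/2$ to $1-2/e$. We have $vP'=e^{-v}-2P$ and $\nu'=-2vP'$, so $\nu$ increases from $0$ to $6/e-2<0.2073$. This gives (1).

The left side of (2) equals $1$ at both endpoints and has second derivative $(2-v)P''>0$.

The function in (3) has second derivative $\int_0^1r^2((1+v)r-2)e^{-vr}dr<0$. At $v=0.6$ its value is below $0.542$ and its slope lies in $[-0.004,0]$, so its tangent there gives (3).

Finally, $\nu''=2\int_0^1r^2(1-vr)e^{-vr}dr>0$. The left side of (4) is therefore convex in $v$, and it is at most $\max(0.172,\ 0.2073\tau+0.077)$.
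\end{proof}

In the next lemma, $x_i$ stands for a client's distance to token $i$. The number $\lambda_i$ is the fraction of token $i$ that the client may continue to rely on after a more distant one of its tokens opens. Choosing these fractions according to the distribution of the $x_i$ is what shortens the proof.

\begin{lemma}\label{lem:comp}
Let $v,y\in(0,1]$, and let $i,h$ be independent samples from one finite distribution. Let $x_i,R_i\ge0$ and $s_i,q_{hi}\in[0,1]$ satisfy $\E x_i=1$ and
\begin{equation}\label{eq:adm}
R_i(1-Pq_{hi})\le x_i+x_h\quad\text{whenever }q_{hi}<1 .
\end{equation}
Put $\rho_i=\E_hq_{hi}$, $g_i=1-Ps_i$ and $\beta_i=(2-s_i)Py$. Then there are $\lambda_i\in[0,1]$ such that, with $\ell=\E\lambda_i$ and $\hat a=1+\nu+2Py\ell$, the quantities
\[
T_i=g_i\bigl((1-\rho_i)R_i-1-x_i\bigr)+\rho_i\bigl(\nu x_i+\beta_i(1+x_i)\bigr)-\lambda_i\E_h\bigl[(1-q_{hi})(x_h-\hat ax_i)_+\bigr]
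\]
satisfy $y\,\E T_i\le2P(y-v)^2$.
\end{lemma}

\begin{proof}
Put
\[
\gamma=P(y-v)_+,\qquad B=(1+v)P+\gamma,\qquad \omega=\gamma^2/B,\qquad \delta=\gamma-\omega .
\]
Since $2Py\le(1+y)P\le B\le2P$, it suffices to prove $\E T_i\le4\omega$. We have $0\le\delta\le B/4\le1/4$. The identity $\omega\,((1+v)P-\delta)=\delta^2$ and Fact~\ref{fact:par}(3) give
\begin{equation}\label{eq:omega}
\omega\ge\delta^2/\kappa+\delta^3/\kappa^2 .
\end{equation}
By Fact~\ref{fact:par}(2), $\nu+B\le1-P+\gamma\le1$. Also $\beta_i+Ps_i\le(1+y)P\le B$. Hence $\beta_i\le g_iB$ and $\nu+\beta_i\le g_i(\nu+B)$. Moreover, for $q\in[0,1]$,
\begin{equation}\label{eq:star}
(\nu+B)q-J(q)\le\gamma q-P(1-P)q^2\le\frac{\gamma^2}{4P(1-P)}\le\omega .
\end{equation}

\emph{Choice of $\lambda$.} By monotonicity, there is $\ell\in[0,1]$ such that $\tau=0.75-0.3\ell$ satisfies $\Pr[x_i<\tau]\le\ell\le\Pr[x_i\le\tau]$. Take $\lambda_i=1$ if $x_i<\tau$ and $\lambda_i=0$ if $x_i>\tau$. Where $x_i=\tau$, choose $\lambda_i$ so that $\E\lambda_i=\ell$. We claim that
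\begin{equation}\label{eq:tau}
\hat a\tau\le1-\psi+\omega .
\end{equation}
Indeed, $\hat a\le1+\nu+(\kappa+\delta+\omega)\ell$ and $\ell\tau\le0.45$. By~\eqref{eq:omega}, $\ell\tau(\delta+\omega)-\omega\le\ell\tau\delta-0.55\delta^2/\kappa\le(\ell\tau)^2/4$. Using Fact~\ref{fact:par}(4) and $\tau^2\le0.5625-0.36\ell$, we get
\[
\hat a\tau+\psi-\omega\le1.2073\tau+0.079+\kappa\ell\tau+(\ell\tau)^2/4\le0.985+0.047\ell-0.09\ell^3<1 .
\]
With $\hat a$ fixed, $T_i$ is linear in $\lambda_i$. We bound it at $\lambda_i=0$ and at $\lambda_i=1$, omitting the index $i$.

\emph{Far tokens: $\lambda=0$ and $x\ge\tau$.} Let $W=\nu x+B(1+x)\le(\nu+B)(1+x)$. Then $T\le gZ$, where
\[
Z=(1-\rho)R+\rho W-(1+x)=\E_h\bigl[(1-q_h)R+q_hW-x-x_h\bigr].
\]
If all $q_h=1$, then $Z\le0$. Otherwise let $\bar q$ be the mean of $q_h$ conditioned on $q_h<1$.

Suppose $R\le(1+x)/(1-P\bar q)$. Then $Z$ is a convex combination of $W-1-x\le0$ and of $(1-\bar q)R+\bar qW-1-x$. The latter is at most $\bar qW-(1+x)J(\bar q)\le\omega(1+x)$ by~\eqref{eq:star}.

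Suppose instead that $R$ is larger. By~\eqref{eq:adm}, each term with $q_h<1$ is at most $q_h(W-(1-P)R)$. These terms therefore have conditional mean at most $\bar qW-(1+x)J(\bar q)\le\omega(1+x)$. A term with $q_h=1$ equals $W-x-x_h$, and
\[
W-x-\omega(1+x)\le\kappa+\delta-(P-\delta)x\le\theta:=\kappa+\delta-(P-\delta)\tau .
\]
In all cases,
\begin{equation}\label{eq:far}
T\le\omega(1+x)+\E_h(\theta-x_h)_+ .
\end{equation}

\emph{Near tokens: $\lambda=1$ and $x\le\tau$.} By~\eqref{eq:adm}, $(1-q_h)R\le(x+x_h)(1-J(q_h))$. Also $(x_h-\hat ax)_+\ge g(x_h-\hat ax)$. Substituting these, and using~\eqref{eq:star} and $J(q)+1-q\ge1-\psi$, we obtain
\[
T\le\omega x+\rho\beta+(1-\rho)g\hat ax-g(1-\psi).
\]
So $T-\omega(1+x)\le\max(\beta,g\hat ax)-g(1-\psi)-\omega$, which is convex in $x$. At $x=0$ this is at most $-\pi$, where $\pi=1-\psi-\kappa-\delta>0$. At $x=\tau$ it is at most $0$, by~\eqref{eq:tau}. Hence
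\begin{equation}\label{eq:near}
T\le\omega(1+x)-\pi(1-x/\tau).
\end{equation}

\emph{Averaging.} Let $m=\E(1-x_i/\tau)_+\in[0,\ell]$ and $\chi=(\theta-\tau)_+$. By convexity, $\E(\theta-x_h)_+\le\theta m+\chi(1-m)$. So \eqref{eq:far} and~\eqref{eq:near} give
\[
\E T_i\le2\omega+(1-\ell)\bigl(\theta m+\chi(1-m)\bigr)-\pi m .
\]
This is linear in $m$. By~\eqref{eq:omega}, the cases $m=0$ and $m=\ell$ follow from three bounds:
\[
(1-\ell)\chi\le\frac{2\delta^2}{\kappa},\qquad
(1-\ell)^2\chi\le\frac{2\delta^3}{\kappa^2},\qquad
\ell\bigl((1-\ell)\theta-\pi\bigr)\le\frac{2\delta^2}{\kappa}.
\]
We have $\chi\le(1.75\delta-0.379(1-\ell))_+$. Maximizing over $\ell$ bounds the first two left sides by $2.03\delta^2$ and $5.6\delta^3$, which suffices.

The third left side is $\ell(A\delta-G)$, where
\[
A=1+(1-\ell)(1+\tau)\le2.75-1.75\ell,\qquad G=1-\psi-\kappa-(1-\ell)(\kappa-P\tau).
\]
By the AM--GM inequality it suffices that $G\ge\kappa\ell A^2/8$. Using $\ell^3\le\ell^2$, we have $\kappa\ell A^2/8\le0.516\ell-0.447\ell^2$. Since $G$ is concave in $P$, we need only check $P=0.264$ and $P=0.5$. There $G-0.516\ell+0.447\ell^2$ is at least
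\[
0.031-0.249\ell+0.526\ell^2\qquad\text{and}\qquad0.113-0.496\ell+0.597\ell^2,
\]
respectively. Both quadratics have negative discriminant.
\end{proof}

\subsection{Analysis}

Fix a client $j$, and let $\fr_j$ be its unweighted fractional cost. Its nearest unit of mass consists of whole tokens, which we call \emph{tracked}, and possibly part of a facility in $X_0$. Let $d^*$ be the largest distance it uses, and let $b^*=(5d^*)^p\le25M\,\fr_j$.

\begin{claim}\label{claim:backup}
The output contains a facility within $5d^*$ of $j$.
\end{claim}

\begin{proof}
This is clear if $j$ uses $X_0$, or if step 3 opens a tracked token. Otherwise, consider the first round in which a tracked token $i$ loses mass. At its start there is a unit of mass within $2d^*$ of $i$, so $R_i\le2d^*/(1-P)\le4d^*$. By~\eqref{eq:kernel} and the property of $\eta_i$, token $i$ loses mass only if a facility within $R_i$ of it is open.
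\end{proof}

For each tracked token the analysis keeps an amount $u_i\le z_i$, initially $1/M$. It is multiplied by the same factors as $z_i$, and we may reduce it further. Other tokens have $u_i=0$. With $X$ the current open set and $c_i=d(j,i)^p$, define
\[
y=\sum_iu_i,\qquad V=\sum_iu_ic_i,\qquad b=\min(b^*,d(j,X)^p),
\]
\[
a=1+\nu+2Py,\qquad \phi=aV+(1-y)b .
\]
At time $0$ we have $a\le\alpha_p$, so $\phi\le\alpha_p\,\fr_j$.

\begin{lemma}\label{lem:drift}
The amounts $u_i$ can be updated so that each round increases $\phi$ by at most $O(\sigma^2)b^*$ in expectation. The constant depends only on $M$ and $D$.
\end{lemma}

\begin{proof}
Only the tracked tokens $i$ and the members of their sets $\Gamma(i)$ matter, since other openings can only lower $b$. There are at most $M(D+1)$ such tokens, so two of them ring with probability $O(\sigma^2)$. Always $0\le\phi\le6b^*$. It therefore suffices to show that the coefficient $\Delta$ of $\sigma$ in the expected change is nonpositive.

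Assume $y>0$, as the other case is trivial. Expectations below use the distribution $u_i/y$. Let $x_i=d(j,i)$ and $\rho_i=\E_hq_{hi}$. When $h$ rings, call the ring \emph{internal} with probability $u_h/z_h$ and \emph{external} otherwise.

\emph{External rings.} A ring of $h$ lowers $y$ by $y_h=\sum_iu_iq_{hi}$, lowers $V$ by $V_h=\sum_iu_iq_{hi}c_i$, and changes $b$ to $b_h=\min(b,c_h)$. Since $2y_hV_h\le\sum_iu_iq_{hi}^2(V+yc_i)$, the potential changes by at most
\[
y_hb_h-aV_h-2Py_h(V-V_h)\le\sum_iu_iq_{hi}\bigl[b_h-ac_i-2PV+Pq_{hi}(V+yc_i)\bigr].
\]
The factors $1-\sigma\eta_i$ contribute $\sum_iu_i\eta_i[b-ac_i-2PV]$ to $\Delta$.

For fixed $i$, the weights $(z_h-u_h)q_{hi}$ and $\eta_i$ sum to $1-y\rho_i=(1-y)+y(1-\rho_i)$. Let $s_i$ be the mean of $q_{hi}$ under these weights, where the weight $\eta_i$ has value $0$ (and $s_i=0$ if all weights vanish). Let $g_i=1-Ps_i$. The corresponding mean of $b_h$, where $\eta_i$ has value $b$, is at most $b$. By~\eqref{eq:kernel} it is also at most $(x_i+g_iR_i)^p$. So these two sources contribute at most
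\[
y\,\E_i\Bigl[(1-y)b+y(1-\rho_i)(x_i+g_iR_i)^p+(1-y\rho_i)\bigl(Ps_i(V+yc_i)-ac_i-2PV\bigr)\Bigr].
\]

\emph{Internal rings.} Let $\lambda_i\in[0,1]$ be chosen below, and put $\hat a=1+\nu+2Py\,\E\lambda_i$. After an internal ring of $h$, we keep the amount $\lambda_iu_i(1-q_{hi})$ if $c_h>\hat ac_i$, and nothing otherwise. The new value of $a$ is at most $\hat a$, and the new $b$ is at most $c_h$. So internal rings contribute at most
\[
V-y^2\,\E_{i,h}\bigl[\lambda_i(1-q_{hi})(c_h-\hat ac_i)_+\bigr]-y\bigl(aV+(1-y)b\bigr).
\]

\emph{Total.} The passage of time contributes $\dot aV$, where $\dot a=\dot\nu+2\dot Py$ and dots denote derivatives in $t$. The terms in $b$ cancel. Condition~\eqref{eq:adm} holds by~\eqref{eq:kernel} and the triangle inequality. If $V=0$, it gives $(1-\rho_i)R_i=0$, and so $\Delta\le0$. Otherwise scale distances so that $V=y$.

For $p=1$, take $\lambda$ from Lemma~\ref{lem:comp}. Collecting terms gives
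\[
\Delta/y\le1+3y-(1+y)a-2Py+\dot a+y\,\E T_i=-2P(y-v)^2+y\,\E T_i\le0 .
\]
The equality uses $\dot P=2P-e^{-v}$ and $\dot\nu-\nu=-2Pv^2$.

For $p=2$, take $\lambda_i=1$, so that $a=\hat a=5$. Using $\max(5x_i^2,x_h^2)\ge4x_i^2+x_h^2$,
\[
\Delta/y\le-4+y\,\E_{i,h}\Bigl[(1-q_{hi})\bigl((2x_i+x_h)^2-\max(5x_i^2,x_h^2)\bigr)\Bigr]\le-4+4y\,\E[x_ix_h]\le0 .\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:round}
For every $M$ and $\xi>0$, there are parameters and a constant $c$ such that Algorithm~\ref{algo:round} has the following guarantees. Its expected cost is at most $\alpha_p+\xi$ times the fractional cost. With probability at least $1-\xi$, it opens at most $N/M+\xi N+c$ tokens. It takes $\tO(N(N+|X_0|))$ work and $\tO(1)$ depth.
\end{theorem}

\begin{proof}
Since $\eta_i+\sum_hz_hq_{hi}=1$, each round multiplies $\E z_i$ by at most $e^{-\sigma}$. By Claim~\ref{claim:backup}, client $j$ pays at most the value of $b$ at time $t_0$, which is at most $\phi+yb^*$. By Lemma~\ref{lem:drift}, the expectation of this is at most $\alpha_p\fr_j+(O(t_0\sigma)+e^{-t_0})b^*$.

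Step 1 opens at most $1+3\zeta N$ tokens in expectation, because $(1-\zeta)^D\le\zeta$ and its last part opens at most $\zeta N$. Given $X_1$, step 2 opens at most $(1+\sigma)N/M$ tokens in expectation, and step 3 at most $e^{-t_0}N$.

The graph joining each $i$ to $\Gamma(i)$ has degree at most $D+D/\zeta$. Whether a token opens in steps 2--3 depends only on the coins within $t_0/\sigma$ hops of it. So, given $X_1$, the number of such tokens has variance at most a constant times $N$.

Choose $\zeta$ small, then $t_0$ large, then $\sigma$ small. Markov's inequality for step 1 and Chebyshev's inequality for steps 2--3 give the bound on the number of tokens. After step 1, there are a constant number of rounds with constant work per token.
\end{proof}

\section{$k$-Median: Anchors}\label{sec:anchor}

This section and the next two apply to both $p=1$ and $p=2$. We first choose the solution to compete with.

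For a solution $O$ and $o\in O$, let $C_o$ be the clients assigned to $o$, let $c_o=\cost(C_o,o)$, and let $R_o=d(o,O\setminus\{o\})$, which may be infinite. Call $o$ \emph{$K$-crowded} if $w(C_o)R_o^p\le\eps^2U/K$.

\begin{lemma}\label{lem:thin}
There are a power of two $K\le2k$ and a solution $O$ with nonempty clusters such that $|O|\le k-\lfloor K/6\rfloor$, $\cost(O)\le(1+3\eps)U$, and fewer than $K$ members of $O$ are $K$-crowded.
\end{lemma}

\begin{proof}
Take an optimal solution with nonempty clusters. Let $K\ge1$ be the least power of two for which it has fewer than $K$ members that are $K$-crowded. If $K=1$ we are done.

Otherwise take $K/2$ members that are $(K/2)$-crowded. The graph joining each facility to its nearest other facility is $3$-colorable. So we can delete at least $K/6$ of these members while keeping the nearest neighbor of each deleted one. By~\eqref{eq:tri}, the cost becomes at most $(1+\eps)U+(2/\eps)\eps^2U$. For the remaining facilities, $w(C_o)$ and $R_o$ do not decrease.
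\end{proof}

We try every value of $K$. Let $\mu=\eps^2U/(74^2K)$, and let $\mathrm{Ball}(j,r)$ be the set of clients within distance $r$ of $j$.

\begin{algo}
\begin{enumerate}
\item For each client $j$, \textbf{in parallel}, let $r_j$ be the least $r\in2^{\mathbb Z}$ with $w(\mathrm{Ball}(j,r))\,r^p\ge\mu$.
\item Start with $Z=\emptyset$ and consider the radii $r$ in increasing order. Among the clients with $r_j=r$ and $d(j,Z)>8r$, add to $Z$ a maximal set with pairwise distances greater than $8r$.
\item Assign each client to its nearest $z\in Z$, forming cells $V_z$. The \emph{anchor} $s_z$ is a new copy of the facility $i$ that minimizes $\cost(V_z,i)$.
\end{enumerate}
\caption{Computing the anchors.}\label{algo:anchor}
\end{algo}

All radii lie between $(\mu/n)^{1/p}$ and $2\mu^{1/p}$, so step 2 of Algorithm~\ref{algo:anchor} computes $O(\log n)$ maximal independent sets. The algorithm takes $\tO(nk)$ work and $\tO(1)$ depth. Distinct $z,z'\in Z$ satisfy $d(z,z')>8\max(r_z,r_{z'})$. Every client $j$ has some $z\in Z$ with $r_z\le r_j$ and $d(j,z)\le8r_j$.

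Let $S$ be the set of anchors; it may have more than $k$ members. For $s=s_z$, write $V_s=V_z$ and $a_s=\cost(V_s,s)$.

\begin{lemma}\label{lem:anchor}
We have $\sum_sa_s=O(U)$. Moreover, for an integer $L=O_\eps(K)$ determined by $\eps$ and $K$, there are $S^-\subseteq S$ and $A\subseteq F$, each of size at most $L$, such that $T=(S\setminus S^-)\cup A$ satisfies
\[
|T|\le k-\lfloor K/6\rfloor,\qquad \cost(T)\le(1+O(\eps))U .
\]
\end{lemma}

\begin{proof}
Take $O$ from Lemma~\ref{lem:thin}, and let $\varrho_o=(\max(\mu,2c_o)/w(C_o))^{1/p}$. At least half the weight of $C_o$ lies within $\varrho_o$ of $o$, and any such client has $r_j<4\varrho_o$. So there is $z(o)\in Z$ with $r_{z(o)}<4\varrho_o$ and $d(o,z(o))\le33\varrho_o$.

Call $o$ \emph{regular} if it is not $K$-crowded and $c_o\le\mu/2$. All but $O_\eps(K)$ members of $O$ are regular.

Let $o$ be regular and $z=z(o)$. Then $R_o>74\varrho_o$, so $\mathrm{Ball}(z,r_z)\subseteq C_o$. In particular $r_z\ge\varrho_o$, and distinct regular facilities have distinct $z(o)$. Since $c_o<\mu$, some client of this ball is closer than $r_z$ to $o$, and so $d(z,o)<2r_z$. Two consequences follow.
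\begin{itemize}
\item[(a)] If $j\in C_o\setminus V_z$, then $d(j,z)>4r_z$. Hence $d(j,o)>\varrho_o$ and $d(j,Z)\le2d(j,o)$.
\item[(b)] If $j\in V_z\setminus C_o$, then $d(j,o)\ge R_o/2>37\varrho_o$. Hence $d(j,o)\le2d(j,Z)$.
\end{itemize}

\emph{Counting.} Each $o\in O$ has $d(z,o)<2r_z$ for at most one $z\in Z$. If $z$ has no such $o$, the clients of $\mathrm{Ball}(z,r_z)$ pay at least $\mu$ in $O$. These balls are disjoint. So all but $O_\eps(K)$ members of $Z$ have the form $z(o)$ with $o$ regular.

\emph{Cost of the anchors.} Call a client \emph{stray} unless it lies in $C_o\cap V_{z(o)}$ for a regular $o$. The sum of $w_jd(j,Z)^p$ over stray clients is $O(U)$. For clients of regular facilities this follows from (a). An irregular $o$ contributes $O(\max(\mu,c_o))$, and fewer than $K$ irregular facilities have $c_o\le\mu/2$. By (b) we conclude that
\begin{equation}\label{eq:cells}
\sum_{o\text{ regular}}\cost(V_{z(o)},o)=O(U).
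\end{equation}
Every other cell $V_z$ contains only stray clients. Take its client minimizing $d(j,z)+d(j,O)$. That client's facility in $O$ is within $2d(j,z)+d(j,O)$ of every $j\in V_z$. Therefore $\sum_sa_s=O(U)$.

\emph{Substitution.} Call a regular $o$ \emph{matched} if $\cost(V_{z(o)},o)\le\eps^2\mu/8$. By~\eqref{eq:cells}, all but $O_\eps(K)$ regular facilities are matched.

Let $o$ be matched, with cell $V=V_{z(o)}$ and anchor $s$. By (a), $w(V)\ge w(C_o)/2$. Since $\cost(V,s)\le\cost(V,o)$, Minkowski's inequality gives $w(V)\,d(s,o)^p\le2^p\eps^2\mu/8$, and so $d(s,o)\le\eps\varrho_o$. By (a) and (b), every client in the symmetric difference $C_o\triangle V$ is at least $\varrho_o$ from $o$. Using $\cost(V,s)\le\cost(V,o)$ again,
\[
\cost(C_o,s)-c_o\le\sum_{j\in C_o\triangle V}w_j\bigl|d(j,s)^p-d(j,o)^p\bigr|\le3\eps\bigl(c_o+\cost(V,o)\bigr).
\]
Let $T$ be $O$ with every matched facility replaced by its anchor. By~\eqref{eq:cells}, the cost rises by $O(\eps)U$.
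\end{proof}

\section{$k$-Median: Reduction to a Small Budget}\label{sec:core}

Although $S^-$ is small, we do not know which anchors belong to it. An LP with one variable per anchor would again have a budget of order $k$. We therefore group the anchors into random classes and give each class one variable. Closing a class will mean giving up just one of its members.

\smallskip\noindent\textbf{Classes and Sites.}
Fix a constant integer $\lambda\ge\eps^{-3}$, and let $\Lambda=\lambda U/L$. An anchor is \emph{heavy} if $a_s>\eps^2U/L$ and \emph{light} otherwise. There are $O(L/\eps^2)$ heavy anchors.

Give each light anchor one of $\lambda^2L$ colors, independently and uniformly. A \emph{class} is a nonempty color class or a single heavy anchor. Let $Q$ be the set of classes, so that $|Q|=O(\lambda^2L)$. A \emph{site} is a class or a single facility of $F$. The sites partition $S\cup F$.

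Let $\varrho_s=(\Lambda/w(V_s))^{1/p}$. A facility $i\in S\cup F$ \emph{can replace} the anchor $s$ if $d(s,i)\le\varrho_s$. The \emph{price} of this replacement is $\cost(V_s,i)$ if $s$ is light, and $0$ if $s$ is heavy. Prices are at most $4\Lambda$.

\smallskip\noindent\textbf{Demands.}
A demand $e$ has a cap $b_e$ and a cost $c(e,g)\le b_e$ for every site $g$. There are two kinds.
\begin{itemize}
\item Each client $j\in V_s$ is a demand. Its cap is $b_j=w_jd(j,s)^p$ if $s$ is light, and $b_j=w_j(d(j,s)+\varrho_s)^p$ if $s$ is heavy. Its costs are $c(j,g)=\min(b_j,w_jd(j,g)^p)$.
\item Each class $a$ is a demand, with cap $5\Lambda$ and $c(a,a)=0$. For $g\ne a$, the cost $c(a,g)$ is the least price at which a member of $g$ can replace a member of $a$; fix a pair that attains it. If there is no such pair, $c(a,g)=5\Lambda$. Let $H_a=\{g:c(a,g)<5\Lambda\}$.
\end{itemize}
The client caps sum to $O(\lambda U/\eps^2)$, and all caps sum to $O(\lambda^3U)$.

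A vector $y\ge0$ on the sites is \emph{feasible} if $y(H_a)\ge1$ for all $a\in Q$. Its value is
\[
\val(y)=\sum_e\int_0^{b_e}\bigl(1-y(\{g:c(e,g)\le r\})\bigr)_+\,dr .
\]
We identify a set of sites with its indicator vector; each demand then pays for its cheapest site in the set. This \emph{reduced instance} is built in $\tO(nk)$ work and $\tO(1)$ depth.

\subsection{Analysis}

We show that the reduced instance has a good solution, and that its solutions can be carried back without loss.

\begin{lemma}\label{lem:exist}
With probability at least $1/2$, there is a feasible set $Y$ of sites with $|Y\setminus Q|\le L$,
\[
|Y|+|S|-|Q|\le k-\lfloor K/6\rfloor+O(L/\lambda),\qquad\text{and}\qquad\val(Y)\le(1+O(\eps))U .
\]
\end{lemma}

\begin{proof}
For $s\in S^-$, let $i(s)$ be its nearest facility in $T$. Call $s$ \emph{removable} if (1) $i(s)$ can replace $s$, (2) the class of $s$ contains no other member of $S^-$, and (3) the site containing $i(s)$ contains no member of $S^-$.

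We have $\sum_sw(V_s)d(s,T)^p\le2(\sum_sa_s+\cost(T))=O(U)$, so (1) fails for $O(L/\lambda)$ anchors. Each of (2) and (3) fails with probability at most $1/\lambda^2$. With probability at least $3/4$, then, all but $O(L/\lambda)$ members of $S^-$ are removable.

Let $Y$ consist of $A$ and all classes without a removable anchor. It is feasible and has the stated size. We bound its value in three parts.

First, the class of a light removable $s$ pays at most $\cost(V_s,i(s))$, and all other classes pay nothing. Since $d(j,i(s))\le d(j,T)+2d(j,s)$, inequality~\eqref{eq:tri} gives
\[
\cost(V_s,i(s))\le(1+\eps)\sum_{j\in V_s}w_jd(j,T)^p+8a_s/\eps .
\]
Over the light anchors of $S^-$, the numbers $a_s$ sum to at most $\eps^2U$.

Second, the clients of the light anchors in $S^-$ pay at most their caps, which total at most $\eps^2U$.

Third, any other client pays at most its cost in $T$, unless its facility in $T$ shares a color with a member of $S^-$. This happens with probability at most $1/\lambda^2$. So with probability at least $3/4$, the caps of the affected clients total $O(U/(\lambda\eps^2))=O(\eps)U$.
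\end{proof}

\begin{lemma}\label{lem:lift}
Let $y$ be feasible, with all entries multiples of $1/M$ in $[0,1]$. In $\tO(nk)$ work and $\tO(1)$ depth, we can compute a vector $\hat y$ on $S\cup F$, with entries on the same grid, such that
\[
|\hat y|=|y|+|S|-|Q|,\qquad\fr(\hat y)\le\val(y).
\]
Moreover, $\hat y$ agrees with $y$ on $F$, and $\hat y_s=1$ for all but $M|Q|$ anchors.
\end{lemma}

\begin{proof}
View site $g$ as having $My_g$ copies. Each class $a$ picks its $M$ cheapest copies, starting with its own. By feasibility they all belong to sites of $H_a$. For each picked copy of a site $g\ne a$, it records the pair $(s,i)$ that attains $c(a,g)$. Set $\hat y_s=1-m_s/M$, where $m_s$ is the number of records that replace $s$. Set $\hat y=y$ on $F$.

Class $a$ makes $M(1-y_a)$ records. This gives the total mass and the last assertion. It also shows that $\hat y_i\ge y_g$ whenever $i\in g$.

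Consider a client $j\in V_s$ and the set $\{i:w_jd(j,i)^p\le r\}$. For $r<b_j$, the set has $\hat y$-mass at least $y(\{g:c(j,g)\le r\})$. So this range of $r$ costs at most what $j$ pays in $\val(y)$.

For $r\ge b_j$, the set contains $s$. A pair $(s,i)$ is recorded at most $M\hat y_i$ times. Hence the set falls short of mass $1$ by at most $1/M$ times the number of records $(s,i)$ with $w_jd(j,i)^p>r$. If $s$ is heavy, there are no such records. If $s$ is light, integrating over $r$ and summing over $j\in V_s$ gives at most $1/M$ times the total price of the records for $s$. Summed over $s$, this is exactly what the classes pay in $\val(y)$.
\end{proof}

\section{$k$-Median: Solving the Reduced Instance}\label{sec:solve}

We distinguish two cases by comparing $K$ with a constant $K_0=K_0(\eps)$, which is fixed in the first case. The two cases use different values of $\lambda$. In both we assume that the set $Y$ of Lemma~\ref{lem:exist} exists.

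\subsection{Large $K$}

\begin{lemma}\label{lem:large}
There is a constant $K_0(\eps)$ such that, if $K\ge K_0$, then with probability $\Omega(\eps)$ we find at most $k$ facilities of cost at most $(\alpha_p+O(\eps))U$.
\end{lemma}

\begin{proof}
Choose $\lambda=O_\eps(1)$ so that the term $O(L/\lambda)$ in Lemma~\ref{lem:exist} is at most $K/24$. Then
\[
|Y|\le k':=\min\bigl\{|Q|+L,\ \ k-\lfloor K/6\rfloor+K/24+|Q|-|S|\bigr\}=O_\eps(K).
\]
The caps sum to $O_\eps(U)$. So Fact~\ref{fact:lp}, with a small enough constant $\xi$, gives a feasible $y$ with $|y|\le k'+K/48$ and $\val(y)\le(1+O(\eps))U$.

Round each $y_g$ to an adjacent multiple of $1/M$, independently and preserving its mean. Call the result $y'$. For any set $E$ of sites, $y'(E)$ has variance at most $y(E)/M$, and hence
\[
\E\bigl(\min(1,y(E))-y'(E)\bigr)_+\le M^{-1/2}.
\]
Restore feasibility by adding $(1-y'(H_a))_+$ to $y'_a$ for each class $a$. Then truncate all entries at $1$.

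The increase in value is bounded by a nonnegative variable of mean $O_\eps(U)/\sqrt M$. The increase in mass is bounded by one of mean $O_\eps(K)/\sqrt M$. For a large enough constant $M$, with probability at least $1/2$ these increases are at most $\eps U$ and $K/48$.

Lemma~\ref{lem:lift} now gives $\hat y$ with $|\hat y|\le k-\lfloor K/6\rfloor+K/12$ and $\fr(\hat y)\le(1+O(\eps))U$. Let $X_0$ be the anchors with $\hat y_s=1$. The rest of $\hat y$ consists of only $N=O_\eps(K)$ tokens.

Apply Theorem~\ref{thm:round} with a constant $\xi\le\eps/4$ for which $\xi N\le K/24$. With probability at least $1-\xi$, the number of open facilities is at most $k-K/24+1+c$. This is at most $k$ when $K\ge K_0:=24(c+1)$. With probability at least $\eps/2$, the cost is at most $1+\eps$ times its expectation. Both events hold with probability at least $\eps/4$.
\end{proof}

\subsection{Small $K$}

\begin{lemma}\label{lem:small}
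If $K<K_0$, then with probability $\Omega_\eps(1)$ we find at most $k$ facilities of cost at most $(1+(3^p-1)/e+O(\eps))U$.
\end{lemma}

\begin{proof}
Now $L=O_\eps(1)$. Choose $\lambda=O_\eps(1)$ so that the term $O(L/\lambda)$ in Lemma~\ref{lem:exist} is less than $1$. By integrality, $|Y|+|S|-|Q|\le k$. By Lemma~\ref{lem:lift} with $M=1$, it suffices to find a feasible set of at most $|Y|$ sites with the stated value.

Write $Y\setminus Q=\{o_1,\dots,o_m\}$. Since $m$ and $|Q|$ are $O_\eps(1)$, we can guess $m$ and $Y\cap Q$. For each class outside $Y$, we also guess which class or which index $l\le m$ serves it. Let $F_l$ be the facilities of $F$ that lie in $H_a$ for every class $a$ served by $l$. Let $f_l(i)$ be the sum of $c(a,i)$ over those classes. Adding one facility from each $F_l$ to $Y\cap Q$ always gives a feasible set.

\emph{Leaders.} Let $B=O_\eps(U)$ be the sum of the client caps, and let $\beta_j=(b_j/w_j)^{1/p}$. Let $\xi$ be a small constant with $1/\xi$ an integer. Let $G_l$ be the clients that $o_l$ serves in $Y$ at a cost below their caps, ordered by the key $d(j,o_l)+\xi\beta_j$.

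Suppose the caps in $G_l$ sum to more than $\xi B$; we guess whether they do. Sample a \emph{leader} $j_l$ from all clients, choosing $j$ with probability $b_j/B$. With probability at least $\xi$, the leader lies in $G_l$ and its predecessors in $G_l$ have total cap at most $\xi B$. Since $d(j_l,o_l)<\beta_{j_l}$, we can guess a multiple $r_l$ of $\xi\beta_{j_l}$ with
\[
d(j_l,o_l)\le r_l\le d(j_l,o_l)+\xi\beta_{j_l}.
\]
Delete from $F_l$ all facilities farther than $r_l$ from $j_l$. Then $o_l$ remains in $F_l$. For every $i\in F_l$ and every $j\in G_l$ that does not precede the leader,
\[
d(j,i)\le d(j,o_l)+2r_l\le3\bigl(d(j,o_l)+\xi\beta_j\bigr).
\]
All guesses and samples succeed together with probability $\Omega_\eps(1)$.

Whichever facility we take from each $F_l$, client $j$ pays at most
\[
b'_j=\min\Bigl\{b_j,\ \min_{g\in Y\cap Q}c(j,g),\ \min_l\max_{i\in F_l}c(j,i)\Bigr\}.
\]
Let $W$ be the total paid by the clients in $Y$. The bounds above give $\sum_jb'_j\le3^pW+(m+27)\xi B$.

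\emph{Rounding.} Suppose we draw one facility from each $F_l$ independently, according to distributions $y_l$. Let $y=\sum_ly_l$. A set $E$ is missed with probability at most $e^{-y(E)}\le1/e+(1-1/e)(1-y(E))_+$. Apart from the fixed cost of the classes served by classes, the expected value is therefore at most
\[
\sum_{l,i}y_l(i)f_l(i)+\Bigl(1-\frac1e\Bigr)\sum_j\int_0^{b'_j}\bigl(1-y(\{i:c(j,i)\le r\})\bigr)_+dr+\frac1e\sum_jb'_j .
\]
When each $y_l$ is concentrated on $o_l$, this expression plus the fixed cost is at most $(1+(3^p-1)/e)\val(Y)+(m+27)\xi B$.

Apply Fact~\ref{fact:lp} to the resulting bound on the expression, together with the constraints $|y_l|\ge1$ and $|y_l|\le1$. Then normalize each $y_l$. This loses a further $O(\xi)(B+U)$. Choosing $\xi$ small enough and applying Markov's inequality completes the proof.
\end{proof}

\paragraph{Running Time Analysis.}
A \emph{trial} fixes $U$ and $K$, computes the anchors, builds the reduced instance, and applies Lemma~\ref{lem:large} or Lemma~\ref{lem:small}. We abandon a trial if it violates the bound on $\sum_sa_s$ in Lemma~\ref{lem:anchor} or exceeds its work or depth bound.

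Since $|Q|\le|S|\le|C|=\tO(k)$, each LP has $\tO(nk)$ nonzeros. Local rounding is applied to $O_\eps(k)$ tokens. A trial therefore takes $\tO(nk)$ work and $\tO(1)$ depth.

There are $\tO(1)$ pairs $(U,K)$, and a trial with the right pair succeeds with probability $\Omega_\eps(1)$. We run $O_\eps(\log n)$ trials per pair, all in parallel. Among their outputs and the solution from preprocessing, we return the cheapest one with at most $k$ facilities. Since $1+(3^p-1)/e\le\alpha_p$, rescaling $\eps$ gives the following theorem.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is an \textsf{RNC} algorithm that, given any $k$ and a metric instance on $n$ points, opens at most $k$ facilities and with high probability is
\begin{itemize}
\item a $(1+2/e+\eps)$-approximation for $k$-median, or
\item a $(5+\eps)$-approximation for $k$-means.
\end{itemize}
It takes $O_\eps(nk\log^{O(1)}n)$ work and $O_\eps(\log^{O(1)}n)$ depth, with exponents independent of $\eps$.
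\end{theorem}

\section{Conclusion}

For metric $k$-median, the best ratio achievable in polynomial time is also achievable with nearly optimal work and polylogarithmic depth. Two limitations remain. Our ratio for $k$-means does not match the hardness bound $1+8/e$, although only the local rounding step loses more than that. The dependence on $\eps$ is also far too large for practical use, and we have not tried to reduce it.

\end{document}
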